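# The Lasso in nearly linear time under the compatibility condition alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We propose a randomized procedure for computing the Lasso in linear regression with many features. If the columns of the $n\times p$ design $X$ are normalized and the Lasso satisfies its usual oracle inequality with complexity $M$, the procedure solves the Lasso to any fixed fraction of that error bound in time $\tilde O(\mathrm{nnz}(X)+M(n+p))$. For an $s$-sparse signal with compatibility constant $\phi$, one has $M=s/\phi^2$. No upper restricted eigenvalue, bound on the entries, or knowledge of $M$ is needed. When $p\ge n$, the time is $\tilde O(np)$ throughout the range in which the oracle inequality is informative. We show that this is optimal up to logarithmic factors, and that methods driven by full gradients need polynomially many passes over the data.

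## 1 Introduction

In many regression problems the features far outnumber the observations, and only a few of them are relevant. Two questions are asked of a method for such problems: (i) how accurate it is, and (ii) how long it takes. When the design matrix is so large that it can be read only a few times, the second question is as pressing as the first.

For the Lasso [21], the first question has a well-known answer. If the columns are normalized and the signal has $s$ nonzero coefficients, the prediction error is of order $\sigma^2s\log p/(n\phi^2)$, where $\phi$ is the compatibility constant, see [4] [6] [22]. The compatibility condition is one-sided. It bounds the curvature of the loss from below and allows the features to be strongly correlated.

The standard answers to the second question need more. The analyses of gradient methods in [1], and of proximal homotopy in [23] and [17], also bound the restricted curvature from above. Their number of passes over the data grows with the restricted condition number, or with its square root. With normalized columns and $\phi$ of order one, that number can still be of order $s$. Nearly linear time is obtained in [16] for matrices that contain a submatrix with bounded entries and the restricted isometry property.

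Randomization gives other routes.

- Multistage stochastic mirror descent [2] [12] [15] avoids the upper eigenvalue when the entries are bounded or light-tailed. A random rotation of the rows makes the entries small, but fills in a sparse matrix. These methods treat the rows as samples, and reach the noise level after order $n$ updates of length $p$. For dense designs they are the closest precursors of our result.
- Interior point methods solve linear programs such as basis pursuit in time $\tilde O(np+n^{2.5})$ [5].
- Methods that sample one row and one column per iteration were developed for matrix games in [11] [10] [8] [9], and applied to $\ell_1$ problems in [14] [13]. Applied directly, their cost grows polynomially with the ratio of $\|\beta\|_1$ to the required accuracy, and hence with the strength of the signal.

We propose a procedure that lowers the penalty in stages. Each stage keeps the current fit, computes its residual correlations once, and solves for a correction by sampling single rows and columns. We show that it attains the guarantees of the Lasso in time
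$$\tilde O\big(\mathrm{nnz}(X)+M(n+p)\big),$$
where $\mathrm{nnz}(X)$ is the number of nonzero entries and $M$ is the complexity term of the oracle inequality. The only assumptions are those of that inequality. The notation $\tilde O$ hides logarithmic factors, including the logarithm of the ratio between the largest and the final penalty. To our knowledge this is the first such bound. It is polynomially smaller than $np$ when $X$ is sparse and $M\ll\min(n,p)$, and it is $\tilde O(np)$ whenever $M\le n\le p$. Under a margin condition, the procedure also solves the Lasso to high precision at a linear rate.

The ingredients are known. Row sampling with truncation is due to Clarkson, Hazan and Woodruff [10]. Centering at an exact gradient is the usual device of variance reduction, see [8]. Geometric reduction of the penalty is used in [23] and [2]. Our contribution is to combine them so that the sampling variance is charged to the prediction norm of the correction. That norm is controlled by the oracle inequality.

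The procedure and its basic properties are given in §2. Its accuracy and running time are established in §3. Lower bounds are proved in §4.

## 2 The procedure and its basic properties

Let $y\in\mathbb R^n$, and let the columns of $X$ have Euclidean norm at most $\sqrt n$. Put $A=X/\sqrt n$ and $b=y/\sqrt n$, so that the columns $A_j$ satisfy $\|A_j\|\le1$. The Lasso with penalty $\mu$ minimizes
$$F_\mu(\beta)=\tfrac12\|b-A\beta\|^2+\mu\|\beta\|_1 .$$
Denote a minimizer by $\beta_\mu$ and the minimum by $F_\mu^*$. Write $Z=\mathrm{nnz}(X)+n+p$. Arithmetic operations, exponentials and uniform random numbers have unit cost, and $X$ is stored both by rows and by columns.

The building block is a *correction step*. Its inputs are a center $\beta^0$, a penalty $\mu$, a radius $R>0$, a step size $0<\eta\le1/8$ and an integer $T\ge1$.

The step works with a list of $N\le4p$ *moves*. Move $k$ has a direction $d_k$, a rate $\rho_k$ and a cap $m_k$. The triples $(d_k,\rho_k,m_k)$ are:

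- $(e_j,1,1)$ and $(-e_j,1,1)$ for each $j$;
- $(-\mathrm{sign}(\beta^0_j)e_j,\,-1,\,|\beta_j^0|/R)$ for each $j$ with $\beta_j^0\ne0$;
- the idle move $(0,0,1)$.

Compute $c=A^\top(b-A\beta^0)$ and put $\ell_k=(\mu\rho_k-c^\top d_k)/R$. Let $B$ be the matrix with columns $B_k=Ad_k$, which need not be formed. Define
$$\mathcal K=\Big\{x:\ 0\le x_k\le m_k,\ \sum_kx_k=1\Big\},\qquad \beta(x)=\beta^0+R\sum_kx_kd_k,$$
$$q(x)=\tfrac12\|Bx\|^2+\ell^\top x .$$

Start with $w_1=(1/N,\dots,1/N)$ and $v_1=0\in\mathbb R^n$. For $t=1,\dots,T$, do the following.

- Set $x_{tk}=\min\{m_k,\ \theta_tw_{tk}e^{-\eta\ell_k}\}$, with $\theta_t>0$ chosen so that $\sum_kx_{tk}=1$.
- Draw a move $k_t$ from the distribution $x_t$, and put $z_t=B_{k_t}$.
- Draw a row $i$ with probability $v_{ti}^2/\|v_t\|^2$, and put $G_{tk}=B_{ik}\|v_t\|^2/v_{ti}$ for all $k$. If $v_t=0$, put $G_t=0$. Let $g_{tk}$ be $G_{tk}$ truncated to $[-1/\eta,1/\eta]$.
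- Set $w_{t+1,k}=x_{tk}e^{-\eta g_{tk}}$ and $v_{t+1}=(1+\eta)\bar z_t$, where $\bar z_t=(z_1+\dots+z_t)/t$.

The output is $\beta(\bar x)$, where $\bar x=(x_1+\dots+x_T)/T$.

The number $\theta_t$ exists because the caps sum to more than one, and it is found by sorting $N$ breakpoints. Hence a correction step costs $O(Z+T(n+p\log 2p))$.

The *full procedure* has inputs $\lambda>0$, $M\ge1$, $0<\varepsilon\le1$ and an integer $K\ge1$.

- Let $J$ be the least nonnegative integer with $2^J\lambda\ge\|A^\top b\|_\infty$. Put $\mu_j=2^{J-j}\lambda$ and $\beta^{(0)}=0$.
- Put $\eta=\varepsilon/5200$. Let $T$ be the least positive integer with $T\ge7056\,M\log(12pT)/(\varepsilon\eta)$. Then $T=O(M\varepsilon^{-2}\log(2pM/\varepsilon))$.
- For $j=1,\dots,J$, run $K$ independent correction steps with center $\beta^{(j-1)}$, penalty $\mu_j$ and radius $42M\mu_j$. Let $\beta^{(j)}$ be the output with the smallest value of $F_{\mu_j}$.
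- Return $\hat\beta=\beta^{(J)}$.

The basic properties of the correction step follow.

**Proposition 2.1.** *For every $x\in\mathcal K$,*
$$F_\mu(\beta(x))-F_\mu(\beta^0)\le R^2q(x).$$
*Every $\beta$ with $\|\beta-\beta^0\|_1\le R$ equals $\beta(u)$ for some $u\in\mathcal K$ at which equality holds.*

*Proof.* With $\Delta=\beta(x)-\beta^0$, we have
$$F_\mu(\beta(x))-F_\mu(\beta^0)=\tfrac12\|A\Delta\|^2-c^\top\Delta+\mu(\|\beta(x)\|_1-\|\beta^0\|_1).$$
A move of rate $-1$ and weight $x_k\le m_k$ decreases $|\beta_j^0|$ by exactly $Rx_k$. The triangle inequality for the other moves then gives
$$\|\beta(x)\|_1-\|\beta^0\|_1\le R\sum_k\rho_kx_k .$$
This proves the first claim.

Now let $\Delta=\beta-\beta^0$. If $\Delta_j\beta_j^0<0$, give weight $\min(|\Delta_j|,|\beta_j^0|)/R$ to the move of rate $-1$ in coordinate $j$. Represent what remains of each $\Delta_j$ by the move of rate $1$ with the same sign. These weights total $\|\Delta\|_1/R\le1$, and the idle move takes the rest. The last display then holds with equality. ∎

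The caps represent the kinks of the penalty exactly. This is needed because many coefficients of $\beta^0$ may be much smaller than $R$.

**Proposition 2.2.** *For every $u\in\mathcal K$,*
$$\sum_{t=1}^T(\ell+g_t)^\top(x_t-u)\le\frac{\log N}\eta+\eta\sum_{t=1}^T\sum_kx_{tk}g_{tk}^2 .$$

*Proof.* Let $D(u,w)=\sum_k\{u_k\log(u_k/w_k)-u_k+w_k\}$, which is nonnegative. By construction,
$$\eta\ell_k+\log(x_{tk}/w_{tk})\le\log\theta_t,$$
and strict inequality is possible only when $x_{tk}=m_k\ge u_k$. Since $u$ and $x_t$ both sum to one,
$$\sum_k\{\eta\ell_k+\log(x_{tk}/w_{tk})\}(u_k-x_{tk})\ge0 .$$
Also
$$\sum_k(u_k-x_{tk})\log(x_{tk}/w_{tk})=D(u,w_t)-D(u,x_t)-D(x_t,w_t).$$
Therefore
$$\eta\ell^\top(x_t-u)\le D(u,w_t)-D(u,x_t).\tag{2.1}$$

Next, $e^{-r}\le1-r+r^2$ for $|r|\le1$. Hence
$$\begin{aligned}D(u,w_{t+1})-D(u,x_t)&=\eta g_t^\top u+\sum_kx_{tk}(e^{-\eta g_{tk}}-1)\\&\le\eta g_t^\top(u-x_t)+\eta^2\sum_kx_{tk}g_{tk}^2 .\end{aligned}\tag{2.2}$$
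Add (2.1) and (2.2), sum over $t$, and use $D(u,w_1)\le\log N$. ∎

The size of $\ell$ does not enter this bound. The residual $b-A\beta^0$ affects the iteration only through $\ell$, so its norm does not enter either.

**Proposition 2.3.** *For every fixed $\beta$ with $\|\beta-\beta^0\|_1\le R$, the output of the correction step satisfies*
$$E\,F_\mu(\beta(\bar x))-F_\mu(\beta)\le4\eta\,\|A(\beta-\beta^0)\|^2+\frac{R^2\log(12pT)}{\eta T}.$$

*Proof.* Take $u$ as in Proposition 2.1. Since $R\,Bu=A(\beta-\beta^0)$, it suffices to show that
$$E\,q(\bar x)\le q(u)+4\eta\|Bu\|^2+\frac{\log(3NT)}{\eta T}.\tag{2.3}$$

Let $E_t$ denote expectation given the draws before iteration $t$. These draws determine $x_t$ and $v_t$. Because $\|B_k\|\le1$,
$$E_tz_t=Bx_t,\qquad E_tG_{tk}=B_k^\top v_t,\qquad E_tg_{tk}^2\le E_tG_{tk}^2\le\|v_t\|^2 .$$
The truncation error satisfies
$$|G_{tk}-g_{tk}|=(|G_{tk}|-1/\eta)_+\le\eta G_{tk}^2/4 .$$
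As $\|x_t-u\|_1\le2$, it follows that
$$E_t\,g_t^\top(x_t-u)\ge v_t^\top B(x_t-u)-\tfrac12\eta\|v_t\|^2 .$$
Taking expectations in Proposition 2.2 gives
$$E\sum_t\{\ell^\top x_t+v_t^\top z_t\}\le T\ell^\top u+E\sum_t\{v_t^\top Bu+\tfrac32\eta\|v_t\|^2\}+\frac{\log N}\eta.\tag{2.4}$$

Put $\tau=1+\eta$. For $\eta\le1/8$ we have $1/\tau-3\eta\ge1-4\eta\ge1/(1+8\eta)$. Hence
$$v_t^\top Bu+\tfrac32\eta\|v_t\|^2\le\frac{\|v_t\|^2}{2\tau}+\frac{1+8\eta}2\|Bu\|^2.\tag{2.5}$$

With $\bar z_0=0$ we have $v_t=\tau\bar z_{t-1}$. Expanding $t\bar z_t=t\bar z_{t-1}+(z_t-\bar z_{t-1})$ gives the identity
$$v_t^\top z_t-\frac{\|v_t\|^2}{2\tau}=\frac\tau2\Big\{t\|\bar z_t\|^2-(t-1)\|\bar z_{t-1}\|^2-\frac{\|z_t-\bar z_{t-1}\|^2}t\Big\}.$$
Since $\|z_t-\bar z_{t-1}\|\le2$, summation yields
$$\sum_t\Big\{v_t^\top z_t-\frac{\|v_t\|^2}{2\tau}\Big\}\ge\frac{\tau T}2\|\bar z_T\|^2-2\tau(1+\log T).\tag{2.6}$$
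Combining (2.4)–(2.6),
$$E\Big\{\ell^\top\bar x+\frac\tau2\|\bar z_T\|^2\Big\}\le q(u)+4\eta\|Bu\|^2+\frac{\log N+2\tau\eta(1+\log T)}{\eta T}.$$

Finally, $\bar z_T-B\bar x$ is the average of $T$ martingale differences, each with second moment at most one. Thus $E\|\bar z_T-B\bar x\|^2\le1/T$. Moreover,
$$\|B\bar x\|^2\le\tau\|\bar z_T\|^2+\frac\tau\eta\|\bar z_T-B\bar x\|^2 .$$
The total remainder, multiplied by $\eta T$, is therefore at most
$$\log N+\tfrac9{32}(1+\log T)+\tfrac9{16}\le\log(3NT).$$
This proves (2.3). ∎

This bound is where the procedure differs from a gradient method. A gradient method must choose its step size according to the largest restricted eigenvalue of $A^\top A$. Proposition 2.3 uses only $\|A_j\|\le1$, and it holds with a constant step size. The error caused by sampling is a fraction $4\eta$ of $\|A(\beta-\beta^0)\|^2$, which shrinks with the penalty.

## 3 Accuracy and running time

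A fixed response is treated in §3.1. The parameter $M$ is chosen from the data in §3.2. Gaussian errors are considered in §3.3, and high precision in §3.4.

### 3.1 The case of a deterministic response

For a set $S$ of features, $\delta_S$ denotes the restriction of $\delta$ to $S$. Let $\lambda>0$ and $M\ge1$. We assume that there are a vector $\bar\beta$ and a set $S$, neither known to the procedure, with the following properties.

**A1** $\ b-A\bar\beta=\zeta+e$, where $\|A^\top\zeta\|_\infty\le\lambda/4$ and $\|e\|^2\le M\lambda^2$.

**A2** $\ \|\bar\beta_{S^c}\|_1\le M\lambda$.

**A3** $\ \|\delta_S\|_1^2\le M\|A\delta\|^2$ whenever $\|\delta_{S^c}\|_1\le3\|\delta_S\|_1$.

In A1, $\zeta$ plays the role of the noise and $e$ that of the approximation error. A2 is approximate sparsity. A3 is the compatibility condition [22]. Indeed, let $\phi(S)$ be the largest $\phi\in[0,1]$ such that $\phi^2\|\delta_S\|_1^2\le|S|\,\|A\delta\|^2$ on the cone in A3. Then A3 holds when $M\ge|S|/\phi^2(S)$. All three assumptions remain true when $M$ or $\lambda$ is increased.

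The next lemma is the usual oracle argument for the Lasso [6], applied to approximate minimizers.

**Lemma 3.1.** *Assume A1–A3, and let $\mu\ge\lambda$. If $F_\mu(\beta)\le F_\mu^*+M\mu^2$, then*
$$\|A(\beta-\bar\beta)\|\le6\sqrt M\mu,\qquad\|\beta-\bar\beta\|_1\le14M\mu .$$

*Proof.* Let $\delta=\beta-\bar\beta$. Define $h,a_1,a_2$ by
$$\|A\delta\|=\sqrt M\mu h,\qquad\|\delta_S\|_1=M\mu a_1,\qquad\|\delta_{S^c}\|_1=M\mu a_2 .$$
We have
$$M\mu^2\ge F_\mu(\beta)-F_\mu(\bar\beta)=\tfrac12\|A\delta\|^2-(\zeta+e)^\top A\delta+\mu(\|\beta\|_1-\|\bar\beta\|_1),$$
and
$$\|\beta\|_1-\|\bar\beta\|_1\ge\|\delta_{S^c}\|_1-\|\delta_S\|_1-2\|\bar\beta_{S^c}\|_1 .$$
By A1 and A2, division by $M\mu^2$ gives
$$\tfrac12h^2-h+\tfrac34a_2-\tfrac54a_1\le3 .$$

Suppose $a_2\le3a_1$. Then $a_1\le h$ by A3, so $\frac12h^2-\frac94h+\frac34a_2\le3$. This gives $a_1\le h<6$ and $a_2\le\frac43(3+\frac{81}{32})<8$.

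Suppose instead that $a_2>3a_1$. Then $\frac12h^2-h+\frac13a_2\le3$. This gives $h<4$ and $a_2\le\frac{21}2$, so $a_1+a_2\le14$. ∎

We now prove the main theorem.

**Theorem 3.1.** *Assume A1–A3. Let $0<\alpha<1$ and $K=\lceil\log_2((J+1)/\alpha)\rceil$. With probability at least $1-\alpha$, the output of the full procedure satisfies*
$$F_\lambda(\hat\beta)\le F_\lambda^*+\varepsilon M\lambda^2,\qquad\|A(\hat\beta-\beta_\lambda)\|^2\le2\varepsilon M\lambda^2,\tag{3.1}$$
$$\|A(\hat\beta-\bar\beta)\|^2\le36M\lambda^2,\qquad\|\hat\beta-\bar\beta\|_1\le14M\lambda.\tag{3.2}$$
*The running time is*
$$O\Big((J+1)K\big\{Z+\varepsilon^{-2}M(n+p\log2p)\log(2pM/\varepsilon)\big\}\Big).$$

*Proof.* Call stage $j$ successful if
$$F_{\mu_j}(\beta^{(j)})\le F_{\mu_j}^*+\varepsilon M\mu_j^2 .$$
Stage $0$ is successful, because $\mu_0\ge\|A^\top b\|_\infty$ makes $0$ a minimizer of $F_{\mu_0}$.

Condition on stages $0,\dots,j-1$, and suppose that stage $j-1$ is successful. Write $\mu=\mu_j$. Apply Lemma 3.1 to $\beta^{(j-1)}$ with penalty $2\mu$, and to $\beta_\mu$ with penalty $\mu$. The triangle inequality gives
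$$\|\beta_\mu-\beta^{(j-1)}\|_1\le42M\mu,\qquad\|A(\beta_\mu-\beta^{(j-1)})\|\le18\sqrt M\mu .$$
Thus $\beta_\mu$ lies within the radius of the correction step. By Proposition 2.3, each of the $K$ outputs exceeds $F_\mu^*$ in expectation by at most
$$1296\,\eta M\mu^2+\frac{1764\,M^2\mu^2\log(12pT)}{\eta T}\le\frac{\varepsilon M\mu^2}2 .$$

The excess is nonnegative. By Markov's inequality it is larger than $\varepsilon M\mu^2$ with probability at most $1/2$. Hence stage $j$ fails with conditional probability at most $2^{-K}$. All stages therefore succeed with probability at least $1-J2^{-K}\ge1-\alpha$.

Success at stage $J$ is the first inequality in (3.1). The optimality condition at $\beta_\lambda$ gives
$$F_\lambda(\beta)-F_\lambda^*\ge\tfrac12\|A(\beta-\beta_\lambda)\|^2\quad\text{for all }\beta,$$
which proves the second. Lemma 3.1 gives (3.2).

The procedure computes $A^\top b$, runs $JK$ correction steps, and evaluates the objective $JK$ times. Each evaluation costs $O(Z)$, and the bound on the running time follows. ∎

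By (3.1), the procedure approximates the Lasso fit itself. Any sharper prediction bound known for the Lasso transfers to $\hat\beta$, with an added error of $\sqrt{2\varepsilon M}\,\lambda$ in the prediction norm.

### 3.2 Choosing the complexity from the data

In practice $M$ is unknown. Fix a budget $M_0\ge1$, and run the full procedure with accuracy $\varepsilon/2$ for each of
$$M=1,2,4,\dots,2^{\lceil\log_2M_0\rceil}.$$
The *adaptive procedure* returns the output with the smallest value of $F_\lambda$.

**Theorem 3.2.** *With probability at least $1-\alpha$, the adaptive procedure satisfies (3.1) and (3.2) simultaneously for all $(\bar\beta,S,M)$ that satisfy A1–A3 with $1\le M\le M_0$. Its running time is $\tilde O(Z+\varepsilon^{-2}M_0(n+p))$.*

*Proof.* If there is no such triple, only the running time needs proof. Otherwise let $M^\circ$ be the smallest power of two, at least $1$, for which A1–A3 can be satisfied. This value is among those tried, and $M^\circ\le2M$ for every admissible $M$.

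By Theorem 3.1, with probability at least $1-\alpha$ the run with $M^\circ$ has excess at most $\varepsilon M^\circ\lambda^2/2\le\varepsilon M\lambda^2$. The selected output has no larger excess. The other inequalities follow as in Theorem 3.1. The bound on the time is obtained by summing over the values tried. ∎

For $p\ge n$, $M_0=n$ and fixed $\varepsilon$, the running time is $\tilde O(np)$ on every design. This budget covers every case in which the oracle inequality is informative. Indeed, the penalties used below satisfy $\lambda^2\ge\sigma^2/n$. For $M>n$ the bound $36M\lambda^2$ then exceeds $\sigma^2$, which is the risk of estimating the mean by $y$ itself.

### 3.3 The case of Gaussian errors

Let $y=f+\xi$, where $f$ is fixed and $\xi\sim N(0,\sigma^2I_n)$. Let $\hat\beta$ be the output of the adaptive procedure with $\varepsilon=1$. Probabilities now refer both to $\xi$ and to the random draws of the procedure.

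**Theorem 3.3.**

*(i) Let $0<\alpha\le1/2$ and $\lambda=4\sigma\sqrt{2\log(p/\alpha)/n}$. For a vector $\bar\beta$ and a set $S$, put*
$$M(\bar\beta,S)=\max\Big\{1,\ \frac{|S|}{\phi^2(S)},\ \frac{\|X\bar\beta-f\|^2}{n\lambda^2},\ \frac{\|\bar\beta_{S^c}\|_1}\lambda\Big\}.$$
*With probability at least $1-2\alpha$,*
$$\frac1n\|X\hat\beta-f\|^2\le49\lambda^2M(\bar\beta,S)$$
*for all $\bar\beta$ and $S$ with $M(\bar\beta,S)\le M_0$.*

*(ii) Let $f=X\beta^*$, where $\beta^*$ is supported on a set $S$ with $|S|\le s$ and $1\le s\le p$. Let $\phi=\phi(S)$, and suppose $s/\phi^2\le M_0$. Take $\lambda=4\sigma\sqrt{2\log(ep/s)/n}$. With probability at least $1-\alpha-(s/(ep))^s$,*
$$\frac1n\|X(\hat\beta-\beta^*)\|^2\le1152\,\frac{\sigma^2s\log(ep/s)}{n\phi^2},\qquad\|\hat\beta-\beta^*\|_1\le\frac{14s\lambda}{\phi^2}.$$

*Proof.* (i) Take $\zeta=\xi/\sqrt n$ and $e=(f-X\bar\beta)/\sqrt n$. A standard normal variable exceeds $t$ in absolute value with probability at most $e^{-t^2/2}$. A union bound therefore gives $\|A^\top\zeta\|_\infty\le\lambda/4$ with probability at least $1-\alpha$. On this event A1–A3 hold with $M=M(\bar\beta,S)$. Apply Theorem 3.2 and the triangle inequality.

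(ii) Let $w=\xi/\sigma$, $t=\sqrt{2\log(ep/s)}$ and
$$\mathcal P=\{r\in\mathbb R^n:\ \|A^\top r\|_\infty\le t\}.$$
Šidák's inequality [20] states that a centered Gaussian vector lies in an intersection of symmetric slabs with probability at least the product of the probabilities of the slabs. Hence
$$P(w\in\mathcal P)\ge\Big(1-\frac s{ep}\Big)^p\ge e^{-s}.$$

The distance $d(w)$ from $w$ to $\mathcal P$ is 1-Lipschitz. By Gaussian concentration, it deviates from its mean by $r$ or more in either given direction with probability at most $e^{-r^2/2}$. The lower tail and the last display give $E\,d(w)\le\sqrt{2s}$. Put $x=s\log(ep/s)$, so that $x\ge s$. The upper tail gives $d(w)\le2\sqrt{2x}$ with probability at least $1-e^{-x}$.

Let $w'$ be the nearest point of $\mathcal P$ to $w$. Put $\zeta=\sigma w'/\sqrt n$ and $e=\sigma(w-w')/\sqrt n$. On the event just described,
$$\|A^\top\zeta\|_\infty\le\lambda/4,\qquad\|e\|^2\le8\sigma^2x/n=s\lambda^2/4 .$$
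Thus A1–A3 hold with $\bar\beta=\beta^*$ and $M=s/\phi^2$, and Theorem 3.2 applies. ∎

For well-conditioned designs, the rate in (ii) is the minimax rate [19] [3]. That the Lasso attains it with a penalty of this order is shown in [3].

Two special cases follow directly.

**Special case I: feature selection.** In the setting of (ii), suppose that for some $0<\kappa\le1$ with $s/\kappa^2\le M_0$,
$$\|A\delta\|\ge\kappa\|\delta\|\quad\text{whenever}\quad\|\delta\|_1\le4\sqrt s\,\|\delta\| .$$
Then $\phi\ge\kappa$. For $\delta=\hat\beta-\beta^*$, either $\|\delta\|\le\|A\delta\|/\kappa$ or $\|\delta\|<\|\delta\|_1/(4\sqrt s)$. In both cases, on the event in (ii),
$$\|\hat\beta-\beta^*\|\le6\sqrt s\,\lambda/\kappa^2 .$$
Selecting the features with $|\hat\beta_j|>6\sqrt s\,\lambda/\kappa^2$ therefore recovers the support exactly, provided that all nonzero coefficients exceed $12\sqrt s\,\lambda/\kappa^2$ in absolute value.

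**Special case II: no noise.** If $y=X\beta^*$, then A1–A3 hold with $M=s/\phi^2$ for every $\lambda>0$. Since $J$ is logarithmic in $1/\lambda$, the error $\|\hat\beta-\beta^*\|_1$ decreases geometrically. Each halving of the bound costs $\tilde O(Z+s(n+p)/\phi^2)$.

### 3.4 Solving the Lasso to high precision

The dependence on $\varepsilon$ in Theorem 3.1 is polynomial. It becomes logarithmic if the features that are nearly active at the solution satisfy the compatibility condition. Let $c^*=A^\top(b-A\beta_\lambda)$. For $0<\gamma\le1$, define
$$\hat S=\{j:\ |c_j^*|>(1-\gamma)\lambda\}.$$

**Theorem 3.4.** *Assume A1–A3, and assume that A3 also holds with $\hat S$ in place of $S$. Given $M$, $\gamma$ and $0<\varepsilon<1$, a vector with excess at most $\varepsilon M\lambda^2$ can be computed with probability at least $1-\alpha$. The computation uses $J+\lceil\log_2(1/\varepsilon)\rceil$ stages, each of cost $\tilde O(Z+\gamma^{-2}M(n+p))$.*

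*Proof.* Theorem 3.1 with accuracy $1$ gives excess at most $M\lambda^2$. We show how to halve a bound $\Gamma\le M\lambda^2$ on the excess of a center $\beta^0$.

With $\delta=\beta^0-\beta_\lambda$,
$$F_\lambda(\beta^0)-F_\lambda^*=\tfrac12\|A\delta\|^2+\sum_j\{\lambda|\beta_j^0|-\lambda|\beta_{\lambda,j}|-c_j^*\delta_j\}.$$
Each term of the sum is nonnegative, because $c^*$ is a subgradient of $\lambda\|\cdot\|_1$ at $\beta_\lambda$. For $j\notin\hat S$ we have $\beta_{\lambda,j}=0$, and the term is at least $\gamma\lambda|\delta_j|$. Hence
$$\|A\delta\|^2\le2\Gamma,\qquad\|\delta_{\hat S^c}\|_1\le\Gamma/(\gamma\lambda).$$

If $\delta$ lies in the cone of A3 for $\hat S$, then $\|\delta\|_1\le4\sqrt{2M\Gamma}$. Otherwise $\|\delta\|_1\le\frac43\Gamma/(\gamma\lambda)$. In both cases $\|\delta\|_1\le R:=6\sqrt{M\Gamma}/\gamma$.

Run the correction step with this radius, with $\eta=1/64$, and with the least $T$ satisfying
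$$T\ge288\,M\log(12pT)/(\gamma^2\eta).$$
By Proposition 2.3 the expected excess is at most $\Gamma/8+\Gamma/8$. The best of $K$ runs therefore has excess at most $\Gamma/2$, except with probability $2^{-K}$. Choose $K$ by a union bound over all stages. ∎

## 4 Lower bounds

We first show that the running time cannot be matched by methods that rely on full gradients. Following [7], call a sequence $\beta^0=0,\beta^1,\beta^2,\dots$ *zero-respecting* if
$$\mathrm{supp}\,\beta^t\subset\bigcup_{r<t}\Big\{\mathrm{supp}\,\beta^r\cup\mathrm{supp}\,A^\top(b-A\beta^r)\Big\}.$$
That is, a feature may enter only after it has had a nonzero correlation with some residual.

This class contains proximal gradient methods, their accelerated and homotopy versions, iterative hard thresholding and orthogonal matching pursuit. It permits exact refitting on the features already selected. The construction below is a block form of Nesterov's chain [18].

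**Proposition 4.1.** *Let $L$ be an even positive integer, $s=2L^3$ and $n=p\ge s$. There are a design with $\|A_j\|\le1$ and $A^\top A\succeq I/3$, and an $s$-sparse vector $\beta^*$, with the following property. If $b=A\beta^*$, every zero-respecting sequence satisfies*
$$\|\beta^t-\beta^*\|_1\ge\tfrac14\|\beta^*\|_1\qquad\text{for all }t\le L/2 .$$

*Proof.* Let $m=2L^2$, and let $H$ be the Laplacian of the path with $L$ vertices. Split the first $s$ coordinates into $L$ blocks of size $m$. On these coordinates let
$$A^\top A=\tfrac13\big(I+H\otimes\mathbf 1_m\mathbf 1_m^\top\big),$$
and extend this matrix by the identity. Its diagonal entries are at most $1$, and it dominates $I/3$.

Define positive numbers $\omega_1>\dots>\omega_L$ by
$$m(\omega_l-\omega_{l+1})=\sum_{i>l}\omega_i\quad(l<L),\qquad\sum_l\omega_l=1 .$$
Then $(I+mH)\omega=e_1$. Also
$$\omega_L\ge\omega_1-\frac{L-1}m\ge\frac1{2L}.$$

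Let $\beta^*$ equal $\omega_l$ on block $l$ and zero elsewhere, so that $\|\beta^*\|_1=m$. The vector $A^\top b$ is supported on the first block, and $A^\top A$ is block tridiagonal. By induction, $\beta^t$ is supported on the first $t$ blocks. For $t\le L/2$ it misses at least $L/2$ blocks, each of mass at least $m/(2L)$. ∎

Such methods thus need order $s^{1/3}$ gradient evaluations, even without noise and with $\phi^2\ge1/3$. On the same design, Theorem 3.1 with $M=3s$ and $\lambda=1/(400L)$ gives an error below $\frac18\|\beta^*\|_1$ after $O(\log s)$ stages.

We next show that, for dense designs, every algorithm must read almost all of the matrix. The proof is a standard change of measure.

**Proposition 4.2.** *Let $n\ge2$, $p\ge4$ and $0<a\le1$. Let $X$ have independent uniform entries $\pm1$. Let $\beta^*=ae_{j_0}$ with $j_0$ uniform on $\{1,\dots,p\}$, and let $y=X\beta^*+\xi$ with $\xi\sim N(0,I_n)$. Suppose that a randomized algorithm is given $y$ and adaptively reads at most*
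$$Q=\frac p{32a^2\log2n}$$
*entries of $X$. Then its output satisfies $P(\|\hat\beta-\beta^*\|_1<a/2)\le1/2$.*

*Proof.* Let $P_j$ be the law of the algorithm's transcript when $j_0=j$. Let $P_0$ be its law when $y$ has the same marginal distribution but is independent of $X$.

Under $P_j$, the entries of $X$ are independent given $y$. Those outside column $j$ are uniform, and $X_{ij}=\pm1$ with probabilities $e^{\pm ay_i}/(2\cosh ay_i)$. Thus the first reading of $X_{ij}$ contributes
$$\log\cosh(ay_i)\le a^2y_i^2/2$$
to $\mathrm{KL}(P_0\|P_j)$, and readings of other columns contribute nothing.

Since $Ee^{\xi_i^2/4}=\sqrt2$, we have
$$E\max_iy_i^2\le2a^2+8\log(\sqrt2n)\le8\log2n .$$
The chain rule now gives
$$\sum_j\mathrm{KL}(P_0\|P_j)\le4a^2Q\log2n=p/8 .$$

Let $\hat\jmath$ maximize $|\hat\beta_j|$. By Pinsker's and Jensen's inequalities,
$$\frac1p\sum_jP_j(\hat\jmath=j)\le\frac1p+\frac14\le\frac12 .$$
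Finally, $\|\hat\beta-\beta^*\|_1<a/2$ implies $\hat\jmath=j_0$. ∎

To compare this with the upper bound, suppose that $n\ge C\log p$ for a large constant $C$. With high probability, all pairs of distinct columns satisfy $|A_j^\top A_l|\le1/6$. For $\delta$ in the cone of A3 with $S=\{j_0\}$,
$$\|A\delta\|\ge|A_{j_0}^\top A\delta|\ge|\delta_{j_0}|/2 ,$$
so A3 holds with $M=4$. With the penalty of Theorem 3.3(i) and a small fixed $\alpha$, the procedure has $\ell_1$ error at most $56\lambda$. Taking $a=113\lambda$ in Proposition 4.2 shows that every algorithm with this guarantee must read
$$\Omega\Big(\frac{np}{\log p\,\log2n}\Big)$$
entries. The time $\tilde O(np)$ is therefore optimal up to logarithmic factors.

The results have three limitations. The constants have not been optimized, and no claim is made about practical speed. We do not know whether the term $M(n+p)$ is necessary for very sparse designs; the variance-reduced and coordinate methods of [8] [9] suggest that it can be lowered. Without the condition of §3.4, the Lasso is solved in nearly linear time only to a fixed fraction of its statistical error bound.
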